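# Almost sure diffusivity and a local limit theorem for directed polymers in the whole weak disorder phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Comets–Yoshida and Lacoin proved that in weak disorder the rescaled directed polymer converges to Brownian motion in probability. We prove that the convergence is almost sure. It is also uniform in the length of the polymer, including infinite length, and it holds for test functions of small Gaussian growth. We further prove a local limit theorem. The only hypothesis is weak disorder: the weights may vanish, and no moment beyond the first is assumed.

## 1. Introduction

### Setting

Let $X$ be simple random walk on $\mathbb Z^d$, with law $P$ and $p_n(x)=P(X_n=x)$. Let $(\zeta_{i,x})$ be i.i.d. nonnegative variables of mean one, with law $\mathbb P$, and let $\mathcal F_N=\sigma(\zeta_{i,x}:i\le N)$. Set
$$W_N(f)=E\Big[f(X)\prod_{i=1}^N\zeta_{i,X_i}\Big],\qquad W_N=W_N(1),\qquad E_Nf=\frac{W_N(f)}{W_N}.$$
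We identify events with their indicators and write $P_N$ for the polymer measure.

Throughout we assume **weak disorder**: $W_\infty=\lim W_N$ satisfies $\mathbb P(W_\infty>0)>0$. Equivalently, $W_N\to W_\infty$ in $L^1$ (see [CY], and [L] for this generality). Since $0$ is absorbing, $\inf_NW_N>0$ on $\{W_\infty>0\}$.

Call $f$ *local* if it depends on finitely many steps. Then $W_N(f)$ is a uniformly integrable martingale, with limit $W_\infty(f)$. On $\{W_\infty>0\}$, the formula $E_\infty f=W_\infty(f)/W_\infty$ defines the infinite polymer measure $P_\infty$.

Interpolate $X$ linearly and put $X^{(n)}_t=X_{nt}/\sqrt n$ for $t\in[0,1]$. Let $\|\cdot\|$ be the supremum norm on the space $C_0$ of continuous paths $[0,1]\to\mathbb R^d$ starting at $0$. Let $B$ be Brownian motion with covariance $I_d/d$ and expectation $\mathbf E$.

### Best previously known results

- **Convergence in probability.** For bounded continuous $\varphi$, one has $E_n\varphi(X^{(n)})\to\mathbf E\varphi(B)$ in probability throughout weak disorder. Comets and Yoshida [CY] proved this under moment assumptions, and also treated $P_\infty$. Lacoin [L] removed the moment assumptions.
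- **Almost sure convergence.** On the lattice this is classical when $\sup_N\mathbb EW_N^2<\infty$ [IS, B, AZ, SZ]. Junk [J2] proved an almost sure central limit theorem in weak disorder for a different model, the Brownian polymer, which has a shear invariance that the lattice model lacks.
- **Local limit theorem.** Sinai [S] and Vargas [V] proved it in the $L^2$ region. Under assumptions on the weights, Junk [J3] extended it to the region $p^*>1+2/d$, where $p^*=\sup\{p:\sup_N\mathbb EW_N^p<\infty\}$.
- **The critical point.** For the usual exponential weights in $d\ge3$, Junk and Lacoin [JL] showed that weak disorder holds at the critical temperature, and that $p^*=1+2/d$ there. So the condition $p^*>1+2/d$ does not cover all of weak disorder.

This account is from memory, as I could not search the literature. I know of no earlier proof of either theorem below.

### New results

**Theorem 1.** *There is $c_d>0$, depending only on $d$, such that the following holds almost surely on $\{W_\infty>0\}$.*

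*(a) We have*
$$\sup_{n\ge1}\ \sup_{0\le N\le\infty}E_N\exp\big(c_d\|X^{(n)}\|^2\big)<\infty .$$

*(b) For every continuous $\varphi:C_0\to\mathbb R$ such that $\varphi(w)e^{-c\|w\|^2}$ is bounded for some $c<c_d$,*
$$\lim_{n\to\infty}\ \sup_{0\le N\le\infty}\big|E_N\varphi(X^{(n)})-\mathbf E\varphi(B)\big|=0 .$$

Taking $N=n$ and $\varphi$ bounded upgrades the main theorem of [L] to almost sure convergence. Taking $N=\infty$ gives a quenched invariance principle for the infinite polymer. All moments converge too. For example, $E_n|X_n|^2/n\to1$ almost surely on $\{W_\infty>0\}$.

For $r<n$, define the backward partition function
$$\widehat W^{n,x}_r=E\prod_{i=0}^{r}\zeta_{n-i,x+X_i}.$$

**Theorem 2.** *Let $r_n\to\infty$ be integers with $r_n<n/2$. For every $\sigma<\infty$,*
$$\lim_{n\to\infty}\ \sup_{|x|\le\sigma\sqrt n,\ p_n(x)>0}\ \mathbb E\left|\frac{W_n(X_n=x)}{p_n(x)}-W_{r_n}\widehat W^{n,x}_{r_n}\right|=0 .$$
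*Moreover, $\sum_x|P_n(X_n=x)-p_n(x)\widehat W^{n,x}_{r_n}|\to0$ in probability, conditionally on $W_\infty>0$.*

In particular, both theorems apply at the critical point. No rate of convergence is claimed, and Theorem 2 does not contain the $L^p$ estimates that [J3] gives in its smaller region.

### Method and external inputs

We never use a rate for $W_N\to W_\infty$. Instead we show that the squared increments of $\sqrt{W_N}$ have summable expectations (§2), and that summability survives a Gaussian weight on the path (§3). A telescoping identity then compares finite and infinite polymers (§4).

We use the inequalities of Doob and Azuma, Donsker's theorem, and Harris's inequality that increasing functions of independent variables are nonnegatively correlated.

For Theorem 2 we also use the classical local limit theorem ([LL, §2.3], applied to the two-step walk). It gives $\sup_yp_\ell(y)\le C\ell^{-d/2}$ and
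$$p_\ell(y)=(2+o(1))\Big(\frac d{2\pi\ell}\Big)^{d/2}e^{-d|y|^2/(2\ell)}\tag{1}$$
as $\ell\to\infty$, uniformly over $|y|\le4\ell^{3/5}$ with $\ell+\sum_iy_i$ even.

Constants $C$ may change from line to line and may depend on $d$ and the law of $\zeta$. The exponents $\kappa,\lambda,\mu$ below depend only on $d$.

## 2. Basic tools

Let $\mathcal A_m=\sigma(X_0,\dots,X_m)$, and let $\theta_{m,y}$ shift the environment by $(m,y)$. We identify a path $\gamma$ of length $m$ with the event that $X$ begins with $\gamma$. Let $f_\gamma(X)$ be the value of $f$ on the path that follows $\gamma$ and then the increments of $X$. For local $f$, the Markov property gives
$$W_N(f\mathbf 1_\gamma)=W_m(\gamma)\,\theta_{m,\gamma_m}W_{N-m}(f_\gamma),\qquad m\le N\le\infty .\tag{2}$$
The two factors on the right are independent. We also have $W_N(f)=W_N(E[f\mid\mathcal A_m])$ for $N\le m$.

For $a,b,s\ge0$ and $x\in\mathbb R$, put
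$$\rho(a,b)=(\sqrt a-\sqrt b)^2,\qquad \Phi(s,x)=\frac{x^2}{s+|x|},\qquad\Phi(0,0)=0 .$$
The function $\rho$ is homogeneous of degree one and, by Cauchy–Schwarz, subadditive. It satisfies
$$\rho(a,b)\le a+b,\qquad b\le2a+2\rho(a,b),\qquad |a-b|^2\le2(a+b)\rho(a,b).\tag{3}$$
The function $\Phi$ is nonincreasing in $s$, and convex and $1$-Lipschitz in $x$. For $K\ge1$,
$$\begin{gathered}\Phi(s/K,x)\le K\Phi(s,x),\qquad\Phi(s,Kx)\le K^2\Phi(s,x),\\ \tfrac14\Phi(a,b-a)\le\rho(a,b)\le2\Phi(a,b-a).\end{gathered}\tag{4}$$

The first lemma uses classical ideas: the energy inequality for supermartingales, and the Hellinger processes of Kabanov, Liptser and Shiryaev.

**Lemma 3.** *Every nonnegative martingale $(M_i)$ satisfies, for finite $T$,*
$$\frac1{10}\,\mathbb E\rho(M_0,M_T)\le\sum_{i=1}^T\mathbb E\rho(M_{i-1},M_i)\le4\,\mathbb E\sup_iM_i .$$

*Proof.* Write $(\mathcal G_i)$ for the filtration. Put $Y_i=\sqrt{M_i}$ and $\alpha_i=Y_{i-1}-\mathbb E[Y_i\mid\mathcal G_{i-1}]\ge0$. The middle expression equals $2S$, where $S=\mathbb E\sum_{i\le T}Y_{i-1}\alpha_i<\infty$.

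Since $\mathbb E[\sum_{j=i}^T\alpha_j\mid\mathcal G_{i-1}]\le Y_{i-1}$, we have $\mathbb E(\sum_{i\le T}\alpha_i)^2\le2S$. Cauchy–Schwarz gives $S\le(\mathbb E\sup M_i)^{1/2}(2S)^{1/2}$, which proves the second inequality.

For the first, let $\tau=T\wedge\inf\{i:M_i\le M_0/4\}$. Since $Y_0\le2Y_{i-1}$ for $1\le i\le\tau$,
$$\mathbb E\rho(M_0,M_\tau)=2\mathbb E[Y_0(Y_0-Y_\tau)]=2\mathbb E\sum_{i\le\tau}Y_0\alpha_i\le4S .$$
On $\{\tau<T\}$,
$$\mathbb E[\rho(M_0,M_T)\mid\mathcal G_\tau]\le M_0+M_\tau\le\tfrac54M_0\le5\rho(M_0,M_\tau).$$
Hence $\mathbb E\rho(M_0,M_T)\le20S$. ∎

The next lemma extends the main lemma of [L], which corresponds to $S=0$. The use of Harris's inequality is Lacoin's idea.

**Lemma 4.** *Let $0\le f\le g$ be local, let $a\le b<\infty$, and let $S\ge0$ be $\mathcal F_a$-measurable. Then*
$$\mathbb E[\Phi(S,W_b(f)-W_a(f))\mid\mathcal F_a]\le\mathbb E[\Phi(S,W_b(g)-W_a(g))\mid\mathcal F_a].$$

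*Proof.* Condition on $\mathcal F_a$. The variables $U=W_b(f)-W_a(f)$ and $V=W_b(g-f)-W_a(g-f)$ are centred, increasing functions of finitely many independent weights. Let $\psi=\Phi(S,\cdot)$. Its right derivative $\psi'$ is bounded and nondecreasing, and $\psi(U+V)\ge\psi(U)+\psi'(U)V$. The last term has nonnegative mean by Harris's inequality. ∎

The following argument is due to Junk [J1] in the case $f_n=1$.

**Lemma 5.** *If each $f_n\ge0$ is $\mathcal A_n$-measurable, then for all $u>0$,*
$$\mathbb P\Big(\sup_{n\le N<\infty}W_N(f_n)>u\Big)\le C\,\mathbb P\Big(\sup_nW_\infty(f_n)>u/2\Big).$$
*In particular, $\mathbb E\sup_NW_N<\infty$.*

*Proof.* Choose $K$ with $\mathbb E(W_\infty-K)_+\le1/4$. Let $Z$ be any convex combination of variables distributed as $W_\infty$. Then $\mathbb EZ=1$ and $\mathbb E(Z-K)_+\le1/4$. From
$$Z\le\tfrac12+K\mathbf 1_{\{Z>1/2\}}+(Z-K)_+$$
we get $\mathbb P(Z>1/2)\ge1/(4K)$.

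Let $\tau$ be the first $N$ such that $W_N(f_n)>u$ for some $n\le N$, and let $\nu$ be the least such $n$. On $\{\tau=N,\nu=n\}$, conditionally on $\mathcal F_N$, the ratio $W_\infty(f_n)/W_N(f_n)$ is such a convex combination, by (2). Summing over $N$ and $n$ proves the inequality with $C=4K$. For the last claim, take $f_n=1$ and integrate in $u$. ∎

For local $f\ge0$, define
$$H_{a,b}(f)=\mathbb E\rho(W_a(f),W_b(f)),\qquad h_N=H_{N-1,N}(1).$$
The functional $H_{a,b}$ is subadditive and homogeneous of degree one. By (2) and the same properties of $\rho$,
$$H_{a,b}(f)\le\sum_{\gamma\text{ of length }m}P(\gamma)\,H_{a-m,b-m}(f_\gamma),\qquad m\le a\le b.\tag{5}$$
In particular,
$$H_{N-1,N}(f)\le E[f]\,h_{N-m}\qquad\text{if $f$ is $\mathcal A_m$-measurable and }m<N.\tag{6}$$
Taking $f=1$ shows that $(h_N)$ is nonincreasing. Lemmas 3 and 5, followed by Cauchy condensation, give
$$\sum_Nh_N<\infty,\qquad\sum_j2^jh_{2^j}<\infty .\tag{7}$$

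## 3. Summability with a Gaussian weight

Put $R_n=\|X^{(n)}\|$, $R_0=0$ and $F_n^s=\exp(sR_n^2)$. Azuma's maximal inequality, applied to each coordinate, gives
$$P(R_n\ge t)\le2d\,e^{-t^2/(2d)}.\tag{8}$$
For $N\le n$ we have $R_n\le R_N+R'$, where $R'$ is independent of $\mathcal A_N$ and distributed as $R_{n-N}$. Therefore
$$E[F_n^s\mid\mathcal A_N]\le CF_N^{2s},\qquad 0\le N\le n,\quad 0\le s\le\tfrac1{8d}.\tag{9}$$
For an integer interval $I=[a,b]$, write $O(I)=\max_{i\in I}|X_i-X_a|$.

For local $f\ge0$, define
$$D_N(f)=\mathbb E\,\Phi\big(W_{N-1},W_N(f)-W_{N-1}(f)\big).$$
This functional is convex, and it is monotone by Lemma 4. By (4), $D_N(Kf)\le K^2D_N(f)$ for $K\ge1$, and
$$H_{N-1,N}(f)\le2D_N(f)\ \text{ if }f\ge1,\qquad D_N(f)\le4H_{N-1,N}(f)\ \text{ if }f\le1.\tag{10}$$

**Proposition 6.** *There is $\kappa\in(0,\frac1{8d}]$ such that $\sum_ND_N(F_N^\kappa)<\infty$.*

*Proof.* Fix integers $N,t\ge2$. For $j\ge0$ with $2^j<N$, let
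$$I_j=[(N-2^{j+1})_+,\,N-2^j],\qquad A_j=\Big\{O(I_j)\ge\tfrac t{14}(2^jN)^{1/4}\Big\}.$$
The intervals $I_j$ cover $[0,N-1]$, and $\sum_{j:2^j<N}2^{j/4}<7N^{1/4}$. If no $A_j$ occurs, then
$$\max_{i\le N}|X_i|<1+\tfrac t2\sqrt N\le t\sqrt N.$$
Thus $\{R_N\ge t\}\subset A:=\bigcup_jA_j$.

By (8), with $c_1=1/(784d)$,
$$P(A_j)\le2d\exp\big(-2c_1t^2\sqrt{N/2^j}\big)\le2d\,e^{-c_1t^2}e^{-c_1\sqrt{N/2^j}}.$$
The event $A$ is the disjoint union of the events $A_j\setminus\bigcup_{i>j}A_i$, and the $j$-th of these belongs to $\mathcal A_{N-2^j}$. Monotonicity of $D_N$, (10), subadditivity of $H$ and (6) give
$$D_N(\mathbf 1_{\{R_N\ge t\}})\le4H_{N-1,N}(A)\le4\sum_jP(A_j)h_{2^j}\le Ce^{-c_1t^2}v_N,$$
where
$$v_N=\sum_{j:2^j<N}h_{2^j}e^{-c_1\sqrt{N/2^j}}.$$
By (7), $\sum_Nv_N\le C\sum_j2^jh_{2^j}<\infty$.

Now take $\kappa=c_1/4$. We have $F_N^\kappa\le\sum_{t\ge1}g_t$, where $g_1=e^{4\kappa}$ and $g_t=e^{\kappa(t+1)^2}\mathbf 1_{\{R_N\ge t\}}$ for $t\ge2$. Only finitely many $g_t$ are nonzero. By convexity,
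$$\begin{aligned}D_N(F_N^\kappa)&\le\sum_{t\ge1}2^{-t}D_N(2^tg_t)\\&\le Ch_N+Cv_N\sum_{t\ge2}2^te^{2\kappa(t+1)^2-c_1t^2}\le C(h_N+v_N).\end{aligned}$$
This is summable over $N\ge2$. The term $N=1$ is finite because $\Phi(s,x)\le|x|$. ∎

Set $\lambda=\kappa/2$ and $\mu=\lambda/144$.

**Corollary 7.** *There is a summable sequence $(u_N)$ such that, whenever $1\le n\le b<\infty$ and $f$ is $\mathcal A_{2n}$-measurable with $1\le f\le F_{2n}^\lambda$,*
$$H_{n,b}(f)\le\sum_{n<N\le b}u_N .$$

*Proof.* For $n<N\le4n$ we have $1\le E[f\mid\mathcal A_N]\le CF_N^\kappa$. This follows from (9) if $N\le2n$, and from $R_{2n}^2\le2R_N^2$ otherwise. Replacing $f$ by $E[f\mid\mathcal A_N]$ does not change $H_{N-1,N}(f)$, so (10) gives $H_{N-1,N}(f)\le CD_N(F_N^\kappa)$.

For $N>4n$, (6) gives $H_{N-1,N}(f)\le Ch_{N-2n}\le Ch_{\lceil N/2\rceil}$.

The claim now follows from Lemma 3, with $u_N=C\big(D_N(F_N^\kappa)+h_{\lceil N/2\rceil}\big)$. ∎

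Write $U_j=\sum_{2^j<N\le2^{j+1}}u_N$, so that $\sum_jU_j<\infty$.

**Proposition 8.** *There is $\Lambda<\infty$ such that, for every integer $L\ge0$ and all deterministic integers $n_j\in[2^j,2^{j+L}]$,*
$$\sum_{j\ge0}\mathbb E\big(W_{n_j}(F^\mu_{2^j})-\Lambda W_{n_j}\big)_+\le C(L+1).$$

*Proof.* Put
$$O_k=2^{-k/2}O([2^k,2^{k+1}]),\qquad f_k=e^{18\mu O_k^2},\qquad w_q=\tfrac13\,2^{-q/2}.$$
Then $\sum_{q\ge1}w_q<1$ and $R_{2^j}\le1+3\sum_{0\le k<j}w_{j-k}O_k$. Jensen's inequality gives
$$F_{2^j}^\mu\le e^{2\mu}\Big(1+\sum_{k<j}w_{j-k}f_k\Big).\tag{11}$$

Since $O_k^2\le8R_{2^{k+1}}^2$, we have $1\le f_k\le F_{2^{k+1}}^\lambda$, and so $C_0:=\sup_kEf_k<\infty$. Also $f_k$ is independent of $\mathcal A_{2^k}$, so $W_{2^k}(f_k)\le C_0W_{2^k}$. Using (3) twice, for $n\ge2^k$,
$$W_n(f_k)\le4C_0W_n+4C_0\,\rho(W_{2^k},W_n)+2\rho\big(W_{2^k}(f_k),W_n(f_k)\big).$$
Corollary 7, applied to $1$ and to $f_k$, now gives for $k<j$
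$$\mathbb E\big(W_{n_j}(f_k)-4C_0W_{n_j}\big)_+\le C\sum_{i=k}^{j+L-1}U_i .$$
Take $\Lambda=e^{2\mu}(1+4C_0)$ and use (11). Grouping terms by $q=j-k$, the sum in the statement is at most
$$C\sum_{q\ge1}w_q(q+L)\sum_iU_i\le C(L+1).\qquad∎$$

## 4. Comparing finite and infinite polymers

On $\{W_\infty>0\}$, let
$$\Delta_m(N)=\sum_{\gamma\text{ of length }m}\rho\big(P_N(\gamma),P_\infty(\gamma)\big),$$
and set $\Delta_m(N)=0$ elsewhere. By (3), for $A\in\mathcal A_m$,
$$P_\infty(A)\le2P_N(A)+2\Delta_m(N),\qquad\sum_\gamma|P_N(\gamma)-P_\infty(\gamma)|\le2\sqrt{\Delta_m(N)}.\tag{12}$$

**Lemma 9.** *Let $s_N=\mathbb E\sqrt{W_NW_\infty}\in[0,1]$. For $m\le N<\infty$,*
$$\mathbb E\big[\sqrt{W_NW_\infty}\,\Delta_m(N)\big]=2(s_N-s_{N-m}).$$

*Proof.* The variable inside the expectation equals
$$2\sqrt{W_NW_\infty}-2\sum_\gamma\sqrt{W_N(\gamma)W_\infty(\gamma)}.$$
By (2), the sum equals $\sum_\gamma W_m(\gamma)\,\theta_{m,\gamma_m}\sqrt{W_{N-m}W_\infty}$, whose mean is $s_{N-m}$. ∎

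For $j,L\ge0$, choose $n_{j,L}$ to minimize $s_n-s_{n-2^j}$ among the $2^L$ multiples $n$ of $2^j$ in $(2^{j+L},2^{j+L+1}]$. In particular, $n_{j,0}=2^{j+1}$. The minimum is at most the average, which is $2^{-L}(s_{2^{j+L+1}}-s_{2^{j+L}})$. These bounds telescope in $j$, so
$$Y_L:=\sum_{j\ge0}\sqrt{W_{n_{j,L}}W_\infty}\;\Delta_{2^j}(n_{j,L})\qquad\text{satisfies}\qquad\mathbb EY_L\le2^{1-L}.\tag{13}$$

## 5. Proof of Theorem 1

### Part (a)

Let
$$Z_L=\sum_j\big(W_{n_{j,L}}(F_{2^j}^\mu)-\Lambda W_{n_{j,L}}\big)_+.$$
Proposition 8 gives $\mathbb EZ_L\le C(L+2)$. Together with (13), this shows that
$$\sum_L\big(2^{L/2}Y_L+(L+1)^{-3}Z_L\big)<\infty\quad\text{almost surely.}$$
On $\{W_\infty>0\}$ we have $\inf_NW_N>0$. Hence there is a finite random $\Xi$ such that, for all $j$ and $L$,
$$\Delta_{2^j}(n_{j,L})\le\Xi\,2^{-L/2},\qquad E_{n_{j,L}}F_{2^j}^\mu\le\Xi\,(L+1)^3 .$$
By (12) and Markov's inequality,
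$$\sup_jP_\infty(R_{2^j}^2\ge L)\le2\Xi\big((L+1)^3e^{-\mu L}+2^{-L/2}\big).$$
Since $\mu<\log2$, it follows that $\sup_jE_\infty F_{2^j}^{\mu/2}<\infty$.

For $2^{j-1}<n\le2^j$ we have $R_n^2\le2R_{2^j}^2$. Thus $\sup_nW_\infty(F_n^{\mu/4})<\infty$ almost surely, the supremum being zero on $\{W_\infty=0\}$. Letting $u\to\infty$ in Lemma 5 gives
$$\sup_{n\le N<\infty}W_N(F_n^{\mu/4})<\infty\quad\text{almost surely.}$$
For $N<n$, (9) gives $W_N(F_n^{\mu/8})\le CW_N(F_N^{\mu/4})$. Dividing by $\inf_NW_N$ proves (a) with $c_d=\mu/8$.

### Part (b)

Since $C_0$ is separable, there is a countable family $\mathcal D$ of Lipschitz functions $C_0\to[1,2]$ that determines weak convergence. Statements about polymer measures below hold almost surely on $\{W_\infty>0\}$.

**Step 1: $N=\infty$ and dyadic $n$.** Fix $\varphi\in\mathcal D$ and an integer $J\ge1$. Let $(T_Jw)(t)=w(t)-w(t\wedge2^{-J})$, and for $j\ge J$ put $g_j=\varphi(T_JX^{(2^j)})$. This function is $\mathcal A_{2^j}$-measurable and independent of $\mathcal A_{2^{j-J}}$. By Donsker's theorem,
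$$W_{2^{j-J}}(g_j)=W_{2^{j-J}}\,Eg_j\longrightarrow W_\infty\,\mathbf E\varphi(T_JB).$$

Since $1\le g_j\le2$, (10) gives $H_{N-1,N}(g_j)\le2D_N(2)\le32h_N$. By Lemma 3 and (7),
$$\sum_{j\ge J}H_{2^{j-J},\,2^{j+1}}(g_j)\le320(J+1)\sum_Nh_N<\infty .$$
Hence $\rho(W_{2^{j-J}}(g_j),W_{2^{j+1}}(g_j))\to0$ almost surely, and so $E_{2^{j+1}}g_j\to\mathbf E\varphi(T_JB)$.

Since $Y_0<\infty$, we have $\Delta_{2^j}(2^{j+1})\to0$. By (12), $E_\infty g_j\to\mathbf E\varphi(T_JB)$ as well. Finally,
$$E_\infty|g_j-\varphi(X^{(2^j)})|\le\operatorname{Lip}(\varphi)\,2^{-J/2}\sup_nE_\infty R_n,$$
and the supremum is finite by (a). Letting $J\to\infty$ gives $E_\infty\varphi(X^{(2^j)})\to\mathbf E\varphi(B)$. As $\mathcal D$ is countable, $X^{(2^j)}$ converges in law to $B$ under $P_\infty$.

**Step 2: $N=\infty$ and all $n$.** Let $(S_rw)(t)=r^{-1/2}w(rt)$. The map $(r,w)\mapsto S_rw$ is continuous on $[\frac12,1]\times C_0$, and $S_rB$ has the law of $B$. For $2^{j-1}<n\le2^j$ we have $X^{(n)}=S_{n/2^j}X^{(2^j)}$. Every subsequence has a further subsequence along which $n/2^j$ converges. By Step 1, $X^{(n)}$ therefore converges in law to $B$ under $P_\infty$.

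**Step 3: uniformity in $N$.** We use an argument of Blackwell and Dubins [BD]. For $\varphi\in\mathcal D$, let
$$\bar\varphi_n=\varphi(X^{(n)})-\mathbf E\varphi(B),\qquad V_k=\sup_{n\ge k}|W_\infty(\bar\varphi_n)|.$$
Then $V_k\le W_\infty$, and $V_k\downarrow0$ almost surely by Step 2. Thus $\mathbb EV_k\to0$. Moreover,
$$\sup_{n\ge k}\sup_N|W_N(\bar\varphi_n)|\le\sup_N\mathbb E[V_k\mid\mathcal F_N].$$
The right side tends to zero in probability by Doob's inequality. It is nonincreasing in $k$, so it tends to zero almost surely. Dividing by $\inf_NW_N$ proves (b) for all $\varphi\in\mathcal D$.

Fix an environment for which this conclusion and (a) hold. For every sequence $(N_n)$ in $\{0,1,\dots,\infty\}$, the law of $X^{(n)}$ under $P_{N_n}$ converges weakly to that of $B$. For any $\varphi$ as in (b), part (a) makes $\varphi$ uniformly integrable under these laws. Thus $E_{N_n}\varphi(X^{(n)})\to\mathbf E\varphi(B)$. Since $(N_n)$ is arbitrary, (b) follows. ∎

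## 6. Proof of Theorem 2

The main task is to prove uniform integrability of the point-to-point partition functions. We first estimate the effect of one block of the environment.

**Lemma 10.** *There are $\eta\in(0,\frac14]$ and a summable sequence $(b_j)$ such that, for $m=2^j$ and every integer $\ell\ge m/\eta$,*
$$\sum_yH_{m,2m}(X_\ell=y)\le b_j .$$

*Proof.* The left side is at most $2$, so we may assume that $j$ is large. Constants in this proof do not depend on $\eta\le1/4$.

By (3) and (8), the terms with $|y|>\ell^{3/5}$ contribute at most $4d\exp(-m^{1/5}/(2d))$, which is summable in $j$. So fix $|y|\le\ell^{3/5}$ with $p_\ell(y)>0$, and put
$$f=\frac{p_{\ell-2m}(y-X_{2m})}{p_\ell(y)},\qquad G=F_{2m}^{\mu/2}.$$
Then $H_{m,2m}(X_\ell=y)=p_\ell(y)H_{m,2m}(f)$.

Choose $t_0>0$ with $2\Lambda e^{-\mu t_0^2}\le1/2$. We claim that, with $K=K(y)=C\exp(C\eta|y|^2/\ell)\ge1$,
$$f\le KG,\qquad E[f\mid\mathcal A_m]\ge K^{-1}\mathbf 1_{\{R_m\le t_0\}}.\tag{14}$$

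For the upper bound, write $z=X_{2m}$. We have $f\le C\exp(d|y||z|/\ell)$. If $|z|\le\ell^{3/5}$, this follows from (1). Otherwise $|z|\ge|y|$, and it follows from $f\le Ce^{d|y|^2/(2\ell)}$. Since $|z|\le\sqrt{2\eta\ell}\,R_{2m}$,
$$\frac{d|y||z|}\ell\le\frac\mu2R_{2m}^2+\frac{d^2\eta}\mu\,\frac{|y|^2}\ell ,$$
which gives the upper bound.

For the lower bound, write $z=X_m$ and suppose $|z|\le t_0\sqrt m$. Then
$$\frac{|y-z|^2}{\ell-m}\le\frac{(1+\eta)|y|^2+(1+\eta^{-1})|z|^2}{(1-\eta)\ell}\le(1+3\eta)\frac{|y|^2}\ell+3t_0^2 .$$
Applying (1) to $E[f\mid\mathcal A_m]=p_{\ell-m}(y-z)/p_\ell(y)$ completes the proof of (14).

Let $\mathcal E=\{W_m(F_m^\mu)\le2\Lambda W_m\}\in\mathcal F_m$. By (9), $W_m(G)\le CW_m(F_m^\mu)$. On $\mathcal E$, Markov's inequality gives $W_m(R_m\le t_0)\ge W_m/2$, and therefore
$$W_m(f)\ge\frac{W_m}{2K}\ge\frac{W_m(G)}{CK}.$$
Use (4), and Lemma 4 with $S=W_m(G)$ and $f\le KG$. On $\mathcal E$, this gives
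$$\mathbb E[\rho(W_m(f),W_{2m}(f))\mid\mathcal F_m]\le CK^3\,\mathbb E[\rho(W_m(G),W_{2m}(G))\mid\mathcal F_m].$$
On $\mathcal E^c$, the left side is at most
$$2W_m(f)\le CKW_m(F_m^\mu)\le2CK\big(W_m(F_m^\mu)-\Lambda W_m\big)_+ .$$
Taking expectations and applying Corollary 7 to $G$, we obtain
$$H_{m,2m}(f)\le CK(y)^3\Big(U_j+\mathbb E\big(W_m(F_m^\mu)-\Lambda W_m\big)_+\Big).$$
The bracket is summable in $j$, by Proposition 8 with $L=0$. Finally, (8) allows us to fix $\eta$ so small that $\sum_yp_\ell(y)K(y)^3$ is bounded uniformly in $\ell$. ∎

**Lemma 11.** *Let $e_n(K)=\sum_x\mathbb E\big(W_n(X_n=x)-Kp_n(x)\big)_+$. Then*
$$\lim_{K\to\infty}\limsup_{n\to\infty}e_n(K)=0.$$

*Proof.* Fix integers $r\ge1/\eta$ and $n>2r$. Starting from $a_0=r$, put $a_{i+1}=a_i+m_i$, where $m_i$ is the largest power of two not exceeding $\eta\min(a_i,n-a_i)$. Stop at the first index $T$ with $n-a_T\le r$, and write $a=a_T<n$.

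Every $m_i$ exceeds $\eta r/2$. A given value $m$ occurs only when $a_i$ is within $2m/\eta$ of $0$ or $n$, so it occurs at most $4/\eta+2$ times.

If $m_i=2^j$, then (5), applied at time $a_i-m_i$, and Lemma 10 give
$$\sum_xH_{a_i,a_{i+1}}(X_n=x)\le\sum_yH_{m_i,2m_i}(X_{n-a_i+m_i}=y)\le b_j .$$
Apply Lemma 3 along $(a_i)$, then (3) and Cauchy–Schwarz. This yields
$$\sum_x\mathbb E\big|W_a(X_n=x)-W_r(X_n=x)\big|\le\varepsilon_r:=C\Big(\sum_{j:2^j>\eta r/2}b_j\Big)^{1/2},\tag{15}$$
and $\varepsilon_r\to0$ as $r\to\infty$.

It remains to handle the two ends of the path. Bounding the weight of one path by the sum of the weights of all paths gives
$$W_r(X_n=x)\le\Gamma\,p_n(x),\qquad W_n(X_n=x)\le\Gamma_x\,W_a(X_n=x),$$
where $\Gamma=(2d)^rW_r$ and $\Gamma_x=(2d)^r\widehat W^{n,x}_{n-a-1}$. For fixed $r$, the law of $\Gamma_x$ belongs to a finite set of integrable laws that does not depend on $n$ or $x$.

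For $p_n(x)>0$, consider the martingale $M_i=W_i(X_n=x)/p_n(x)$. For any $K'>0$,
$$\begin{aligned}\mathbb E(M_n-K)_+&\le\mathbb E[M_a;M_a>K']+\mathbb E(K'\Gamma_x-K)_+\\&\le2\mathbb E|M_a-M_r|+2\mathbb E(\Gamma-K'/2)_++\mathbb E(K'\Gamma_x-K)_+ .\end{aligned}$$
Multiply by $p_n(x)$, sum over $x$ and use (15). We get
$$\lim_{K\to\infty}\limsup_ne_n(K)\le2\varepsilon_r+2\mathbb E(\Gamma-K'/2)_+ .$$
Let $K'\to\infty$, and then $r\to\infty$. ∎

**Proof of Theorem 2.** Let $\delta_r=\sup_{i\ge r}\mathbb E|W_i-W_r|$, which tends to zero. Fix $r$ and $K$. Take $n$ large, $k=\lfloor n/2\rfloor$, and $|x|\le\sigma\sqrt n$ with $p_n(x)>0$. By the classical local limit theorem, there is $C_\sigma$ such that $p_i(y)\le C_\sigma p_n(x)$ for all $y$ and all $i\ge n/4$.

*Removing the weights at times in $(r,k]$.* Put
$$g(z)=\frac{\theta_{k,z}W_{n-k}(X_{n-k}=x-z)}{p_n(x)}.$$
This function is independent of $\mathcal F_k$, and $W_n(X_n=x)/p_n(x)=W_k(g(X_k))$. Also
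$$\sum_zp_k(z)\,\mathbb E(g(z)-C_\sigma K)_+\le C_\sigma e_{n-k}(K).$$
Conditionally on $g$, apply Lemma 4 with $S=0$ to $g(X_k)\wedge C_\sigma K\le C_\sigma K$. This gives
$$\mathbb E\big|W_k(g(X_k))-W_r(g(X_k))\big|\le C_\sigma K\delta_r+2C_\sigma e_{n-k}(K).\tag{16}$$

*Removing the weights at times in $(k,n-r)$.* Let $W'$ denote partition functions in the reversed environment $\zeta'_{i,y}=\zeta_{n-i,x+y}$, for $1\le i<n-k$. Put $\tilde g(z)=W_r(X_k=z)/p_n(x)$. Since $k-r\ge n/4$, we have $\tilde g\le C_\sigma W_r$. Reversing the path gives
$$W_r(g(X_k))=\zeta_{n,x}\,W'_{n-k-1}\big(\tilde g(x+X_{n-k})\big).$$
Set $V=\zeta_{n,x}W'_r(\tilde g(x+X_{n-k}))$. Lemma 4 with $S=0$, applied to $W'$ conditionally on $\mathcal F_r$ and $\zeta_{n,x}$, gives
$$\mathbb E|W_r(g(X_k))-V|\le C_\sigma\delta_r.\tag{17}$$

*Factorization.* Explicitly,
$$V=\zeta_{n,x}\sum_{z,z'}W_r(X_r=z)\,W'_r(X_r=z')\,\frac{p_{n-2r}(x+z'-z)}{p_n(x)}.$$
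By (1), the ratio tends to $1$, uniformly over the allowed $x$ and the finitely many relevant $z,z'$. Hence $\mathbb E|V-W_r\widehat W_r^{n,x}|\to0$ uniformly in $x$.

Since $r_n<n/2$, the forward and backward factors use disjoint parts of the environment. Once $r_n\ge r$, this gives
$$\mathbb E\big|W_r\widehat W_r^{n,x}-W_{r_n}\widehat W_{r_n}^{n,x}\big|\le2\delta_r .$$
Combining these bounds with (16) and (17), the upper limit of the supremum in Theorem 2 is at most
$$(C_\sigma K+C_\sigma+2)\delta_r+2C_\sigma\limsup_ne_n(K).$$
Let $r\to\infty$ and then $K\to\infty$. Lemma 11 gives the first assertion.

For the second, sum the first against $p_n(x)$. The points with $|x|>\sigma\sqrt n$ contribute at most $2P(|X_n|>\sigma\sqrt n)$, and $\sigma$ is arbitrary. Hence
$$\sum_x\big|W_n(X_n=x)-p_n(x)W_{r_n}\widehat W^{n,x}_{r_n}\big|\to0\quad\text{in }L^1.$$
Now divide by $W_n$. On $\{W_\infty>0\}$ we have $W_n\to W_\infty>0$ and $W_{r_n}/W_n\to1$. The sums $\sum_xp_n(x)\widehat W_{r_n}^{n,x}$ have mean one, so they are tight. The second assertion follows. ∎
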